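\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Gropes and Whitney towers give different filtrations of knot concordance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
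We show that for every integer $h\geq 5$ there are knots which bound Whitney towers of height $h$ in the $4$--ball, and so are $(h-2)$-solvable, but which bound no grope of height $h$. The quotient of the two filtrations has infinite rank. The obstruction is an analogue for knots of a Milnor invariant, obtained by deforming a dihedral representation inside $O(5)$. It rests on a substitute for Stallings' theorem at primes dividing the torsion of a $4$--manifold. The same tool shows that linking forms do not classify rational homology spheres up to topological rational homology cobordism, and that the topological nonorientable $4$--genus is unbounded.
\end{abstract}

\maketitle

\section{Introduction}

This paper carries over to knots the comparison of geometric filtrations that Conant, Schneiderman and Teichner made for string links and homology cylinders \cite{CST}. The aim is to decide whether the two standard approximations to a slice disk, gropes and Whitney towers, are equally hard to construct. There are two ways to measure them, and we recall both.
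\begin{itemize}
\item \emph{Order.} A link bounds a Whitney tower of order $n$ if and only if it bounds a grope of class $n+1$ \cite{S1}, and if and only if it is trivial modulo concordance and order $n$ clasper surgeries \cite{CST2}. On string links this filtration is compared in \cite{CST} with the Johnson filtration, by means of the Artin representation. On knots it detects only the Arf invariant \cite{S2}.
\item \emph{Height.} Cochran, Orr and Teichner \cite{COT} introduced three filtrations of the knot concordance group which see much more:
\begin{itemize}
\item $\cG_h$ consists of the knots bounding a grope of height $h$ in $B^4$;
\item $\cW_h$ consists of the knots bounding a Whitney tower of height $h$ in $B^4$;
\item $\cF_h$ consists of the $h$-solvable knots.
\end{itemize}
\end{itemize}
By \cite{S1} and \cite[Thm.~8.12]{COT} there are inclusions
\[
\cG_h\subseteq\cW_h\subseteq\cF_{h-2},
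\]
and for $h=2.5$ all three groups consist of the algebraically slice knots \cite[Thm.~1.1]{COT}. For links, Otto \cite{O} separated the grope filtration from the solvable one using Milnor invariants. Knots have no Milnor invariants, and the signature obstructions used to show that a knot bounds no grope are obstructions to solvability. So it has remained open whether, for knots, gropes give the same filtration as the other two. Our main result is that they do not.

\begin{thm}\label{thm:main}
For every integer $h\geq 5$ there are knots $K_p$, indexed by the odd primes, such that:
\begin{enumerate}
\item each $K_p$ bounds a smooth Whitney tower of height $h$ in $B^4$;
\item no nontrivial linear combination of the $K_p$ bounds a grope of height $h$, even a locally flat one in a topological homology $4$--ball.
\end{enumerate}
Hence $\cW_h/\cG_h$ and $\cF_{h-2}/\cG_h$ have infinite rank, in both the smooth and the topological categories.
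\end{thm}

The knots $K_p$ are built in Section~\ref{sec:knots} by clasper surgeries on ribbon knots, and part (2) is proven in Section~\ref{sec:compare}. The method needs $h\geq5$. We do not settle the heights $3$ and $4$, and we do not treat half-integer heights.

The Artin representation of a string link is a concordance invariant because, by Stallings' theorem \cite{Sta}, the meridians control the nilpotent quotients of the complement of any concordance. To find enough generators in the case of a knot one has to pass to a cover. The cover of the $4$--manifold may then have first homology which does not come from its boundary. For this reason invariants of Milnor type tend to give only ribbon obstructions for knots, as in the work of Park and Powell \cite{PP}. The next result removes the difficulty for one well-chosen character, and that turns out to be enough. Here a \emph{character} is a homomorphism to $S^1$, and $H_*(-;\chi)$ is homology with coefficients in $\C$ twisted by $\chi$.

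\begin{thm}\label{thm:characters}
Let $Y\subset X$ be connected finite complexes with $H_1(X;\Z)$ finite, and let $\chi_0$ be a character of $\pi_1Y$ whose order is a power of a prime $p$. If $\chi_0$ extends over $X$, then it has an extension $\chi$ of $p$-power order with $H_1(X,Y;\chi)=0$.
\end{thm}

There is no hypothesis on the $p$-torsion of $X$, in contrast with the covering arguments of Casson and Gordon \cite{CG1,CG2} and the iterated $p$-covers of Cha \cite{Cha}. The proof uses the determinant identity behind Furtw\"angler's principal ideal theorem \cite{Fu}. Theorem~\ref{thm:characters} also has two quick consequences in the topological category.

\begin{cor}\label{cor:lens}
The lens spaces $L(p^2,1)$, for $p$ an odd prime, have metabolic linking forms but are linearly independent in the topological rational homology cobordism group. In particular, $L(9,1)$ bounds no topological rational homology ball.
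\end{cor}

\begin{cor}\label{cor:nonorientable}
A connected locally flat nonorientable surface in $B^4$ bounded by the connected sum of $k$ copies of the $(2,9)$ torus knot has first Betti number at least $k/3$.
\end{cor}

See \cite{KL} for the comparison of rational homology cobordism with the Witt group of linking forms. Gilmer and Livingston \cite{GL} used Casson-Gordon invariants to show that the nonorientable \emph{ribbon} genus is unbounded, and Corollary~\ref{cor:nonorientable} follows their strategy without the ribbon hypothesis. We know of no earlier proof of either corollary.

Besides Theorem~\ref{thm:characters}, the proof of Theorem~\ref{thm:main} relies on a positivity argument. We deform a dihedral representation inside $O(5)$ one order at a time, in the manner of \cite{GM}. By Chern-Weil theory each obstruction class has square zero. The knots are arranged so that the relevant part of a twisted intersection form is definite. This forces the obstructions to vanish up to the order at which the claspers become visible. At that order the claspers contribute a positive amount to the square, and a grope has no way to cancel it.

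Section~\ref{sec:characters} contains the proofs of Theorem~\ref{thm:characters} and its two corollaries. Section~\ref{sec:knots} recalls the definitions of height, constructs the $K_p$ and finds their Whitney towers. Section~\ref{sec:compare} shows that they bound no gropes.

\section{Extending characters over $4$--manifolds}\label{sec:characters}

Manifolds are compact, connected, oriented and topological unless otherwise stated. For a character $\chi$ on a $4$--manifold $W$, let $\sign_\chi W$ be the signature of the hermitian intersection form on $H_2(W;\chi)$. We use two standard facts.
\begin{enumerate}
\item[(F1)] If $W$ is closed and $\chi$ has finite order then $\sign_\chi W=\sign W$, since both sides are bordism invariants and a finite cyclic group has no rational homology in positive degrees. So if $\partial W=Y$, the Casson-Gordon invariant $\sigma(Y,\chi)=\sign_\chi W-\sign W$ depends only on $Y$ and $\chi|_Y$. It is additive under connected sum \cite{CG1}.
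\item[(F2)] Let $\Sigma$ be a connected locally flat surface bounded by a knot in a homology $4$--ball. The double cover $Z$ branched along $\Sigma$ has $H_1(Z;\Q)=0$ and $b_2(Z)=b_1(\Sigma)$ (see e.g.~\cite{GL}).
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:characters}}
We begin with the determinant identity, including a proof for completeness.

\begin{lem}\label{lem:det}
Let $F$ be free on $x_1,\dots,x_n$, and let $r_i=x_i^{e_i}c_i$ with $e_i\geq1$ and $c_i\in[F,F]$. Let $A=\bigoplus_i\Z/e_i$ be the corresponding abelian quotient of $F$. Over $\Z[A]$, the Fox matrix $(\partial r_i/\partial x_k)$ has determinant $\sum_{a\in A}a$.
\end{lem}

\begin{proof}
Put $\Lambda=\Z[x_1^{\pm1},\dots,x_n^{\pm1}]$, and let $\partial$ be the Koszul differential on $\bigwedge\Lambda^n$ with $\partial\mathbf e_k=x_k-1$. Let $u_i\in\Lambda^n$ be the $i$th row of the Fox matrix, and let $u_i'=(1+x_i+\dots+x_i^{e_i-1})\mathbf e_i$. Then $\partial u_i=\partial u_i'=x_i^{e_i}-1$. The $x_k-1$ form a regular sequence, so $u_i-u_i'=\partial z_i$ with $z_i\in\bigwedge^2\Lambda^n$.

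Let $\omega$ be a product of $n-1$ factors taken from the $u_k$ and $u_k'$. Since $z_i\wedge\omega$ has degree $n+1$ it vanishes, and so $\partial z_i\wedge\omega=-z_i\wedge\partial\omega$. This is zero over $\Z[A]$. Hence over $\Z[A]$ the rows $u_i$ can be replaced by the $u_i'$ one at a time without changing the determinant.
\end{proof}

Now choose $x_1,\dots,x_n\in\pi_1X$ which generate $\pi_1X$ together with the image of $\pi_1Y$. After Nielsen transformations, the finite group $A=H_1(X,Y;\Z)$ is the direct sum of the cyclic groups generated by the $x_i$, of orders $e_i\geq1$. So there are words $r_i=x_i^{e_i}c_i\in\pi_1Y*F$ which are trivial in $\pi_1X$, where $c_i$ lies in $[F,F]$ once the letters from $\pi_1Y$ are deleted. Let $J=(\partial r_i/\partial x_k)$, viewed over $\Z[H_1(X;\Z)]$. For every $\chi$, the space $H_1(X,Y;\chi)$ is a quotient of the cokernel of $\chi(J)$. It therefore suffices to find an extension with $\chi(\det J)\neq0$.

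Let $P$ be the $p$-primary quotient of $H_1(X;\Z)$, let $P_0\subset P$ be the image of $\pi_1Y$, and let $G=P/P_0$, which is the $p$-primary quotient of $A$. The $p$-primary component of an extension of $\chi_0$ is again an extension, so $\chi_0$ is a character of $P_0$. Let $\cO\subset\C$ be the ring generated by its values, and set
\[
\mathcal R=\cO\otimes_{\Z[P_0]}\Z[P].
\]
This ring is a free $\cO$-module, so it embeds in $\C\otimes_\cO\mathcal R$. The latter is a product of copies of $\C$, one for each extension of $\chi_0$ to $P$. Thus we only need $\det J\neq0$ in $\mathcal R$.

The reduction $\cO\to\F_p$ sends all $p$-power roots of unity to $1$. It induces a ring homomorphism $\mathcal R\to\F_p[G]$ which sends the letters from $\pi_1Y$ to $1$. By Lemma~\ref{lem:det}, the image of $\det J$ is
\[
\frac{|A|}{|G|}\sum_{g\in G}g\in\F_p[G],
\]
which is nonzero because $|A|/|G|$ is prime to $p$. $\hfill\square$

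\subsection{Characters which extend}
The characters needed to apply Theorem~\ref{thm:characters} come from the usual linking form argument.

\begin{lem}\label{lem:extend}
Let $W$ be a $4$--manifold with $H_1(W;\Q)=0$. Suppose that $Y=\partial W$ is a connected sum of lens spaces, of which $k$ have order $p^2$ and the rest have order prime to $p$. Suppose that the cokernel of the intersection form on $H_2(W;\Z)/\mathrm{torsion}$ is generated by $c$ elements. Then there is a character $\chi_0$ of $Y$ with $\chi_0^p=1$ which extends over $W$ and is nontrivial on at least $(k-c)/2$ summands.
\end{lem}

\begin{proof}
Localize all groups at $p$. Let $P=\partial H_2(W,Y)$ be the kernel of $H_1(Y)\to H_1(W)$, and let $P_0\subset P$ be the image of the torsion subgroup of $H_2(W,Y)$. Up to sign, the linking number of $\partial u$ and $\partial v$ is the rational intersection number $u\cdot v$ modulo $\Z$. So $P_0$ is orthogonal to $P$, and $|P_0||P|\leq p^{2k}$. The group $P/P_0$ is generated by $c$ elements and killed by $p^2$, so $|P|\leq p^{2c}|P_0|$. Hence $|P|\leq p^{k+c}$.

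Therefore $H_1(Y)/P$ has order at least $p^{k-c}$, and needs at least $(k-c)/2$ generators. It is a subgroup of $H_1(W)$, so its characters extend. Those killed by $p$ form a subspace of $\F_p^k$ of dimension at least $(k-c)/2$. Finally, a subspace of dimension $s$ contains a vector with at least $s$ nonzero coordinates.
\end{proof}

\subsection{Proof of Corollaries~\ref{cor:lens} and \ref{cor:nonorientable}}
Let $W$, $Y$ and $\chi_0$ be as in Lemma~\ref{lem:extend}, with $p$ odd. Suppose that the $k$ distinguished summands are equally oriented copies of $L(p^2,1)$, and that $\chi_0$ is nontrivial on exactly $s\geq1$ of them. Then $\dim H_1(Y;\chi_0)=s-1$.

Take the extension $\chi$ given by Theorem~\ref{thm:characters}. Then $\dim H_1(W;\chi)\leq s-1$, and $H_3(W;\chi)=0$ by duality. Also $H_0(W;\chi)=0$. The Euler characteristic of $W$ is $1+b_2(W)$, so $\dim H_2(W;\chi)\leq b_2(W)+s$, and
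\[
|\sigma(Y,\chi_0)|\leq 2b_2(W)+s.
\]
On the other hand, by \cite[Lem.~3.1]{CG1} the characters of order $p$ on $L(p^2,1)$ have invariants $2r(p-r)-1\geq3$, for $0<r<p$, up to one overall sign. So $|\sigma(Y,\chi_0)|\geq3s$, and we conclude that
\begin{equation}\label{eq:s}
s\leq b_2(W).
\end{equation}

If a nontrivial combination of the $L(p^2,1)$ bounded a rational homology ball, Lemma~\ref{lem:extend} would give $s\geq1$ for any prime occurring in it, contradicting \eqref{eq:s}. The linking form of $L(p^2,1)$ vanishes on the subgroup of order $p$, so it is metabolic. This proves Corollary~\ref{cor:lens}.

For Corollary~\ref{cor:nonorientable}, let $b<k$ be the first Betti number of the surface, and let $W$ be the double branched cover. Its boundary is a sum of $k$ copies of $L(9,1)$, and $b_2(W)=b$ by (F2). Lemma~\ref{lem:extend} and \eqref{eq:s} give $(k-b)/2\leq s\leq b$. $\hfill\square$

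\section{Symmetric claspers on ribbon knots}\label{sec:knots}

\subsection{Conventions}
We write $[a,b]=aba^{-1}b^{-1}$, and $\pi^{(m)}$ for the derived series of a group $\pi$.

A \emph{grope of height $1$} is a compact connected oriented surface with one boundary circle. A grope of height $h$ is obtained from such a surface, the \emph{first stage}, by attaching gropes of height $h-1$ along a standard symplectic basis of curves. Its boundary lies in the $h$th derived subgroup of its fundamental group. As in \cite{COT}, gropes in $4$--manifolds are embedded and framed: a neighborhood of the grope is the product of an interval with its standard neighborhood in $\R^3$.

A \emph{Whitney tower of height $h$} bounded by a knot has $h$ layers, the first of which is an immersed disk. Each later layer consists of framed Whitney disks which pair all the intersections within the previous layer, and whose interiors miss all the earlier layers. For claspers we follow \cite{Hab,CT}.

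\subsection{The ribbon summands}
For an odd prime $p$, let $R_p$ be a $2$-bridge knot with double branched cover $L(p^2,p-1)$. It is ribbon \cite{CG2}. Fix a ribbon disk, and let $Q_p$ be the double cover of $B^4$ branched along it. We replace $R_p$ by its mirror image, if necessary, to obtain the sign in the next lemma.

\begin{lem}\label{lem:ball}
The group $\pi_1Q_p$ is cyclic of order $p$, and every character of order $p$ on $\partial Q_p$ extends over $Q_p$. For each nontrivial character $\chi$ of $\pi_1Q_p$, the space $H_2(Q_p;\chi)$ is one-dimensional and negative definite.
\end{lem}

\begin{proof}
The manifold $Q_p$ is a rational homology ball, and $\pi_1\partial Q_p\to\pi_1Q_p$ is onto because the disk is ribbon. This gives the first sentence. It follows that $H_i(Q_p;\chi)=0$ for $i\neq2$, so $H_2(Q_p;\chi)$ has dimension one.

By (F1), the sign can be computed on any rational homology ball with the same boundary over which $\chi$ extends. We use the quotient of the Milnor fiber of $xy=z^p$ by the free action $(x,y,z)\mapsto(\zeta x,\zeta^{-1}y,\zeta z)$ of the $p$th roots of unity \cite{W}. This Milnor fiber has the negative definite intersection form $A_{p-1}$, and the twisted forms of the quotient are its restrictions to eigenspaces.
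\end{proof}

\subsection{The knots $K_p$}\label{subsec:Kp}
Fix $h\geq5$, and start with the connected sum of seven copies of $R_p$. Its group contains meridians $t,s_1,\dots,s_7$ such that $t$ and $s_i$ generate the group of the $i$th summand. Put $x_i=[t,s_i]$. For each subset $I=\{i_0<i_1<i_2<i_3\}$ of $\{1,\dots,7\}$, define
\begin{equation}\label{eq:words}
w_k^{2}=[x_{i_0},x_{i_k}],\qquad w_k^{m+1}=[w_{k+1}^{m},w_{k+2}^{m}],\qquad r_I=w_1^{h-1}.
\end{equation}
Here $k\in\{1,2,3\}$ is read modulo $3$, and the superscripts are indices. So $r_I$ is an iterated commutator of $2^{h-1}$ meridians, bracketed according to the complete binary tree $T$ of height $h-1$.

Consider the standard capped grope of height $h-1$ in $\R^3$ with all stages of genus one. Its neighborhood is a ball. Embed this ball in $S^3$ so that it meets the knot exactly in one cocore arc of each cap. By choosing the arcs along which the caps reach the knot, we can make the tips of the grope represent any prescribed meridians. We choose them so that the boundary of the grope represents $r_I$, with its first stage carrying the dual curves $w_2^{h-2}$ and $w_3^{h-2}$.

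For every $I$ take two such gropes, with all the balls disjoint. Join their two oriented boundaries by a positive clasp, to get a Hopf link $\ell_I\cup\ell_I'$. Zero-framed surgery on all these Hopf links returns $S^3$, and we define $K_p$ to be the resulting knot.

\subsection{Proof of Theorem~\ref{thm:main}(1)}
Surgery on $\ell_I\cup\ell'_I$ is surgery on a basic clasper whose two leaves bound the two gropes. A leaf bounding a genus one surface can be traded for a node with two leaves (\cite[Prop.~2.7, Move~10]{Hab}; see also \cite{CT}). Doing so repeatedly gives a simple tree clasper whose tree $\langle T,T\rangle$ consists of two copies of $T$ joined at their roots.

A knot obtained from the unknot by concordances and simple tree clasper surgeries bounds a Whitney tower with the same trees \cite{CST2}. So $K_p$ bounds a framed Whitney tower all of whose unpaired intersections have tree $\langle T,T\rangle$. We may split this tower and move each unpaired intersection to any chosen edge of its tree \cite[Lems.~13 and 14]{ST}, and we choose the central edge.

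Every Whitney disk now corresponds to a complete binary tree of some height $j\leq h-1$. It pairs two intersections between disks whose trees have height $j-1$, and its interior meets only a disk whose tree has height $j$. Placing it in layer $j+1$ gives a Whitney tower of height $h$. $\hfill\square$

\section{Comparing gropes with Whitney towers}\label{sec:compare}

This section proves part (2) of Theorem~\ref{thm:main}. Suppose that a nontrivial sum $K=\#_q\,a_qK_q$ bounds a grope of height $h$ in a homology $4$--ball $B$, with first stage $\Sigma$ of genus $g$. After replacing $K$ by $-K$ if necessary, fix a prime $p$ with $a_p>0$. We call each summand $\pm K_q$ of $K$ a \emph{block}.

\subsection{A closed branched cover}
The knot $K$ is obtained by surgery on $N$ Hopf links from a ribbon knot $R$, which is a connected sum of knots $\pm R_q$. Let $V$ be the result of attaching $2$-handles to $B^4$ along these links. The ribbon disk for $R$ becomes a disk in $V$ bounded by $K$, and its union with $\Sigma$ is a closed surface in $V\cup-B$. The double cover branched along this surface is a closed $4$--manifold
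\[
X=Z_R\cup C\cup-Z
\]
with covering involution $\iota$. Here $Z_R$ covers $B^4$ and is a boundary connected sum of rational balls $\pm Q_q$. The piece $C$ covers the trace of the surgeries, and $Z$ covers $B$.

Let $\Pi$ be the fundamental group of the complement of the branch surface, modulo the squares of the meridians. Then $\Pi=\pi_1X\rtimes\langle t\rangle$, where the meridian $t$ has order two and acts as $\iota$. The analogous group $\Pi_R$ for $Z_R$ is the free product of the dihedral groups $D_i=\langle t,s_i\rangle$, one for each summand of $R$, amalgamated over $\langle t\rangle$. The element $x_i$ generates the rotation subgroup of $D_i$.

We single out two kinds of \emph{marked surfaces} in $X$.
\begin{itemize}
\item Each Hopf link $\ell_I\cup\ell_I'$ gives two tori $L_I,L_I'\subset V$. They are formed from the cores of the two handles, the trace of the crossing change which undoes the clasp, and the first stages of the two gropes. They have trivial normal bundles and meet in one point, which is positive if the block is $+K_q$. This pair lifts to two pairs in $C$, which are exchanged by $\iota$.
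\item Let $\alpha,\beta$ be a dual pair of basis curves on $\Sigma$. The preimage of the second stage bounded by $\alpha$ is a closed surface $F_\alpha\subset Z$, the double of that stage. Similarly we get $F_\beta$. They meet transversely in the one point $\alpha\cap\beta$, and they have trivial normal bundles because the grope is framed. The involution $\iota$ preserves each of them and \emph{reverses its orientation}.
\end{itemize}
Altogether there are $n=2N+g$ disjoint pairs, all lying in $X_0=C\cup-Z$ and missing $Z_R$. The fundamental group of every marked surface maps into $\Pi^{(h-2)}$. For the tori this holds by \eqref{eq:words}. For $F_\alpha$ and $F_\beta$ it holds because the basis curves of a second stage bound gropes of height $h-2$ in $B\setminus\Sigma$.

The manifold $X_0$ is obtained from $-Z$ by attaching $4N$ $2$-handles. By (F2) we have $H_1(X_0;\Q)=0$ and $b_2(X_0)=2n$. So the marked surfaces give a hyperbolic basis of $H_2(X_0;\Z)/\mathrm{torsion}$. Since $Z_R$ is a rational ball, they also give a basis of $H_2(X;\R)$, and $b_1(X)=0$.

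The following result will be proven in Section~\ref{subsec:definite}. In it, $o\cdot o$ denotes the hermitian self-intersection of a class $o\in H^2(X;\chi)$.

\begin{prop}\label{prop:definite}
There is a character $\chi$ of $\pi_1X$, of $p$-power order, such that:
\begin{enumerate}
\item in some block $K_p$, the character $\chi$ is nontrivial on at least four of the seven summands $Q_p$;
\item the restriction $H^1(X;\chi)\to H^1(Z_R;\chi)$ is an isomorphism;
\item if $o\in H^2(X;\chi)$ vanishes on $Z_R$ and on all the marked surfaces, then $o\cdot o\geq0$, with equality only if $o=0$.
\end{enumerate}
\end{prop}

\subsection{Deforming a dihedral representation}
The map $1+\iota_*$ on $H_1(X;\Z[\frac12])$ factors through the first homology of $V\cup-B$, which is zero. So $\chi\circ\iota_*=\overline\chi$. Hence $\chi$ extends to a dihedral representation of $\Pi$ on the Euclidean plane $U=\C$, with $t$ acting by complex conjugation. Adding a trivial summand $\R^3$ with orthonormal basis $e_1,e_2,e_3$, we get
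\[
\rho_1\colon\Pi\to O(U\oplus\R^3)=O(5).
\]

Give $\fg=\so(5)$ the positive definite invariant form $\langle x,y\rangle=-\frac12\operatorname{tr}(xy)$. As a $\Pi$-module it splits orthogonally:
\[
\fg=\fk\oplus\fp,\qquad\fk=\so(2)\oplus\so(3),\qquad\fp=U\otimes\R^3.
\]
The subgroup $\pi_1X$ acts trivially on $\fk$, and all of $\Pi$ acts trivially on $\so(3)$. We have $[\fk,\fk]=\so(3)$, and on $\fp$ the bracket is
\begin{equation}\label{eq:bracket}
[u\otimes v,u'\otimes v']=-\langle v,v'\rangle\,u\wedge u'-\langle u,u'\rangle\,v\wedge v'\ \in\fk.
\end{equation}

Let $G_j=O(5,\R[\eps]/\eps^j)$. The reduction $G_{j+1}\to G_j$ is onto, with kernel $1+\eps^j\fg$. So a lift $\rho_j\colon\Pi\to G_j$ of $\rho_1$ has an obstruction class in $H^2(\Pi;\fg)$, which vanishes exactly when $\rho_j$ lifts to $G_{j+1}$. Let $o(\rho_j)\in H^2(X;\fg)$ be its pullback. We record three properties.
\begin{enumerate}
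\item[(a)] If $o(\rho_j)=0$ then $\rho_j$ lifts. Indeed $H^2(\Pi;\fg)\to H^2(\pi_1X;\fg)\to H^2(X;\fg)$ is a composition of injections.
\item[(b)] The class $o(\rho_j)$ vanishes on $Z_R$. Indeed $\pi_1Z_R$ is a free product of finite cyclic groups, so $H^2(\pi_1Z_R;\fg)=0$.
\item[(c)] Let $F$ be a marked surface, with standard generators $a_i,b_i$ of $\pi_1F$. Choose lifts $\tilde a_i,\tilde b_i\in G_{j+1}$ of their images under $\rho_j$. With a suitable sign convention, $\prod_i[\tilde a_i,\tilde b_i]=1+\eps^j\,o(\rho_j)(F)$.
\end{enumerate}
The next result will be proven in Section~\ref{subsec:square}.

\begin{prop}\label{prop:square}
For every lift $\rho_j$, the class $o=o(\rho_j)$ satisfies $\langle o\cup o\rangle[X]=0$.
\end{prop}

\subsection{Proof of Theorem~\ref{thm:main}(2)}
Put $d=2^{h-3}$. We choose a first order deformation, lift it to $G_d$, and show that the next obstruction contradicts Proposition~\ref{prop:square}.

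\smallskip\noindent{\bf The first order deformation.}
By Proposition~\ref{prop:definite}(1), in some block $K_p$ there is a set $I_0=\{i_0<i_1<i_2<i_3\}$ such that each $\zeta_k=\chi(x_{i_k})$ is a nontrivial $p$th root of unity. Put $v_{i_k}=1\otimes e_k\in\fp$ for $k=1,2,3$, and put $v_i=0$ for all other summands of $R$. Each $v_i$ is fixed by $t$. So there is a crossed homomorphism $\xi\colon\Pi_R\to\fp$ given on $D_i$ by $\xi(\gamma)=v_i-\gamma v_i$.

Taking $t$-invariants in Proposition~\ref{prop:definite}(2) shows that $H^1(\Pi;U)\to H^1(\Pi_R;U)$ is an isomorphism. Hence $\xi$ is the restriction of a crossed homomorphism on $\Pi$, which we also call $\xi$. Define $\rho_2=(1+\eps\xi)\rho_1\colon\Pi\to G_2$.

For a set $I$ in any block, let $\hat r_I\in\fg$ be obtained from the formulas \eqref{eq:words} by replacing each $w_k^2$ by $\xi(w_k^2)$, and each later commutator by a Lie bracket. In every block other than the chosen one $\xi$ vanishes, so $\hat r_I=0$.

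We claim that $\hat r_{I_0}\neq0$. For $I_0$ we have
\[
\xi(w_k^2)=u_k\otimes e_k,\qquad u_k=-(1-\zeta_0)(1-\zeta_k).
\]
The ratio $z=u_k/u_l$ satisfies $\bar z=\zeta_l\zeta_k^{-1}z$. Since $p$ is odd, $\bar z\neq-z$, and so $\langle u_k,u_l\rangle\neq0$. By \eqref{eq:bracket}, the element corresponding to $w_k^3$ is a nonzero multiple of $e_{k+1}\wedge e_{k+2}$. The bracket of any two of these three basis elements of $\so(3)$ is plus or minus the third. By induction the same description holds for all $w_k^m$ with $m\geq3$, which proves the claim.

\smallskip\noindent{\bf Values on the marked surfaces.}
Let $\rho_j$ be any lift of $\rho_2$, with $2\leq j\leq d$. Dihedral groups are metabelian, so $\rho_j$ takes $\Pi^{(2)}$ into $1+\eps\fp+O(\eps^2)$. The commutator of $1+\eps^ax+\cdots$ and $1+\eps^ay+\cdots$ is $1+\eps^{2a}[x,y]+\cdots$. So for $m\geq3$, and modulo $\eps^j$,
\[
\rho_j(\Pi^{(m)})\subset1+\eps^{2^{m-2}}\fk+O(\eps^{2^{m-2}+1}).
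\]
We apply this with $m=h-2\geq3$, for which $2^{m-2}=d/2$, and use (c).
\begin{itemize}
\item If $j<d$, the commutators in (c) are trivial modulo $\eps^{\min(2j,d)}$, hence modulo $\eps^{j+1}$. So $o(\rho_j)$ vanishes on all marked surfaces.
\item If $j=d$, the value of $o(\rho_d)$ on each marked surface lies in $[\fk,\fk]=\so(3)$. On every lift of $L_I$ or $L_I'$ this value is $\hat r_I$. The choices of lift and of base path do not matter, since $\Pi$ acts trivially on $\so(3)$.
\end{itemize}

\smallskip\noindent{\bf Lifting to $G_d$.}
For any $j\leq d$, decompose $o=o(\rho_j)$ into its component $o_\fk\in H^2(X;\fk)$ and its three components $o_1,o_2,o_3\in H^2(X;\chi)$ along $\fp=U^3$. Proposition~\ref{prop:square} says that
\begin{equation}\label{eq:energy}
\langle o_\fk\cup o_\fk\rangle[X]+\sum_{k=1}^3o_k\cdot o_k=0.
\end{equation}
The $o_k$ vanish on the marked surfaces by the previous step, and on $Z_R$ by (b). So Proposition~\ref{prop:definite}(3) applies to them.

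If $j<d$ then $o_\fk=0$, because the marked surfaces span $H_2(X;\R)$. Then \eqref{eq:energy} forces $o_1=o_2=o_3=0$, and $\rho_j$ lifts by (a). By induction we obtain a lift $\rho_d$.

\smallskip\noindent{\bf The contradiction.}
For $j=d$, the class $o_\fk$ takes its values in $\so(3)$. It is pulled back from $\Pi$, which acts trivially on $\so(3)$, so it is invariant under $\iota$. Since $\iota$ reverses the orientations of the surfaces $F_\alpha$ and $F_\beta$, the class $o_\fk$ vanishes on all of them. Computing in the hyperbolic basis, only the two lifts of each pair $L_I,L_I'$ contribute:
\[
\langle o_\fk\cup o_\fk\rangle[X]=4\sum_I(L_I\cdot L_I')\,\langle\hat r_I,\hat r_I\rangle .
\]
The terms outside the chosen block are zero. In that block $L_I\cdot L_I'=+1$, and $\hat r_{I_0}\neq0$. So the first term of \eqref{eq:energy} is positive while the others are nonnegative, which is impossible. $\hfill\square$

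\begin{rem}
The last step is where gropes differ from Whitney towers. The surfaces which make a knot solvable miss the branch locus, so each one lifts to two copies exchanged by $\iota$. An invariant class can be nonzero on them, as it is on the lifts of $L_I$ and $L_I'$. The second stages of a grope end on the branch locus, and an invariant class must vanish on their doubles.
\end{rem}

\subsection{Proof of Proposition~\ref{prop:definite}}\label{subsec:definite}
Apply Lemma~\ref{lem:extend} to $X_0$, with $k=7a_p$ and $c=0$. We get a character of order $p$ on $\partial X_0=-\partial Z_R$ which extends over $X_0$, and which is nontrivial on exactly $s\geq7a_p/2$ summands. There are $a_p$ blocks $K_p$, so at least four of these summands lie in one block. This gives (1). By Lemma~\ref{lem:ball} the character also extends to a character $\chi_0$ of $Z_R$, and so $\chi_0$ extends over $X$. Theorem~\ref{thm:characters} provides an extension $\chi$ with $H_1(X,Z_R;\chi)=0$.

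The space $Z_R$ is homotopy equivalent to the wedge of its summands, so $\dim H_1(Z_R;\chi)=s-1$. Hence
\[
b:=\dim H_1(X;\chi)\leq s-1.
\]
The Euler characteristic of $X$ is $2+2n$, and $H_0(X;\chi)=0$. By Poincar\'e duality, $H_2(X;\chi)$ has dimension $2+2n+2b$ and carries a nonsingular form. By (F1) its signature is $\sign X=0$.

The character $\chi$ is trivial on each pair of marked surfaces, so these surfaces span a hyperbolic subspace of dimension $2n$. Its orthogonal complement $H'$ is nonsingular, with signature zero and dimension $2+2b\leq2s$.

The marked surfaces miss $Z_R$, so $H_2(Z_R;\chi)$ maps into $H'$. Because $a_p>0$, every summand on which $\chi$ is nontrivial is a positively oriented $Q_p$. By Lemma~\ref{lem:ball}, the space $H_2(Z_R;\chi)$ is therefore negative definite of dimension $s$, and it injects into $H'$.

As $H'$ has signature zero, it follows that $\dim H'=2s$ and $b=s-1$. So the surjection $H_1(Z_R;\chi)\to H_1(X;\chi)$ is an isomorphism, which gives (2) by duality. It also follows that the orthogonal complement of $H_2(Z_R;\chi)$ in $H'$ is positive definite. A class $o$ as in (3) is Poincar\'e dual to an element of this complement. $\hfill\square$

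\subsection{Proof of Proposition~\ref{prop:square}}\label{subsec:square}
We must show that $\langle o\cup o\rangle$ vanishes in $H^4(X;\R)$. This can be checked on the finite cover of $X$ on which $\rho_1$ is trivial. We replace that cover by a homotopy equivalent smooth manifold $M$, not necessarily compact or four-dimensional.

On $M$ the representation $\rho_j$ takes values in the kernel of $G_j\to G_1$. This kernel is a contractible nilpotent Lie group with Lie algebra $\eps\fg[\eps]/\eps^j$. So $\rho_j$ is the holonomy of a flat connection on a trivial bundle, given by a form
\[
A=\sum_{i=1}^{j-1}\eps^iA_i,\qquad A_i\in\Omega^1(M;\fg).
\]
Regard $A$ as a form with values in the polynomial Lie algebra $\fg[\eps]$. Its curvature is then
\[
\Omega=dA+\tfrac12[A,A]=\eps^j\omega+O(\eps^{j+1}).
\]
Modulo $\eps^{j+1}$ this curvature is central. So $\omega$ is closed, and the holonomy around the boundary of a singular disk is $1\pm\eps^j\int\omega$. Thus $\omega$ represents $\pm o$.

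Finally, the Chern-Simons identity
\[
\langle\Omega\wedge\Omega\rangle=d\Bigl(\langle A\wedge dA\rangle+\tfrac13\langle A\wedge[A,A]\rangle\Bigr)
\]
holds over $\R[\eps]$. Comparing the coefficients of $\eps^{2j}$ shows that $\langle\omega\wedge\omega\rangle$ is exact. $\hfill\square$

\end{document}
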